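\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Kt}{\mathcal K^t}
\newcommand{\Kc}{\mathcal K^c}
\newcommand{\Cu}{\mathcal C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\Ha}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introquestion}[introtheorem]{Question}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{introassumptions}[introtheorem]{Assumptions}
\numberwithin{equation}{section}

\title{Kleiman's criterion on almost complex four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

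\begin{document}

\begin{abstract}
Let $J$ be a tamed almost complex structure on a closed four-manifold, with rational anti-invariant cohomology. We prove that a class contains a symplectic form taming $J$ if and only if it is positive on the closed cone of $J$-holomorphic curves, and that the curves also determine the almost K\"ahler cone. This covers every tamed $J$ when $b^+=1$, and the generic tamed $J$ for any $b^+$. Moreover, on every closed almost K\"ahler four-manifold with integral symplectic class, Donaldson's divisors can be made holomorphic for the given $J$.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected four-manifold with an almost complex structure $J$. A closed $2$-form $\omega$ \textit{tames} $J$ if $\omega(v,Jv)>0$ for all $v\neq0$, and is \textit{compatible} with $J$ if it is also $J$-invariant. The classes of such forms make up convex cones $\Kc\subseteq\Kt\subseteq H^2(M,\R)$.

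By a \textit{curve} we mean the image of a nonconstant $J$-holomorphic map from a closed connected Riemann surface. We use the same letter for a curve, its current of integration, and its Poincar\'e dual class. The \textit{curve cone} $\Cu$ is the convex cone generated by these classes.

On a projective surface, the criteria of Nakai--Moishezon and Kleiman recover the ample cone from the curves. Li and Zhang \cite{LZ,Zh} asked for almost complex versions, concentrating on the case $b^+=1$, where Seiberg--Witten theory supplies curves. We consider the problem for all $b^+$:

\begin{introquestion}\label{question}
Suppose $J$ is tamed. Is $\Kt$ dual to the curve cone? Do the curves determine $\Kc$?
\end{introquestion}

Let $H_J^+$ and $H_J^-$ be the spaces of classes of closed $J$-invariant and $J$-anti-invariant forms. They are orthogonal complements for the intersection form \cite{DLZ}, so $\Cu\subseteq H_J^+$. A very general complex torus has no curves, so some hypothesis is needed.

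\begin{introassumptions}\label{assum}
The almost complex structure $J$ is such that
\begin{enumerate}
\item some closed $2$-form tames $J$, and
\item \label{rational} $H_J^-$ is spanned by rational classes.
\end{enumerate}
\end{introassumptions}

\begin{introtheorem}\label{main}
Under Assumptions \ref{assum},
\begin{align*}
\Kt&=\{\alpha\in H^2(M,\R):\alpha\cdot\beta>0\text{ for all }\beta\in\overline\Cu\setminus\{0\}\},\\
\Kc&=\{\alpha\in\operatorname{int}\Cu:\alpha\cdot\Gamma>0\text{ for every curve }\Gamma\},
\end{align*}
where the interior is taken in $H_J^+$.
\end{introtheorem}

A generic $J$ has $H_J^-=0$ \cite{TWZZ1}, so Theorem \ref{main} applies on every closed symplectic four-manifold. When $b^+=1$, condition \eqref{rational} is automatic:

\begin{introcorollary}\label{cor one}
If $b^+(M)=1$ and $J$ is tamed, then $\Kt=\Kc$. A class lies in this cone if and only if it is positive on $\overline\Cu\setminus\{0\}$, if and only if it has positive square and is positive on every curve.
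\end{introcorollary}

For integrable $J$, the Nakai--Moishezon criterion is due to Buchdahl \cite{Bu} and Lamari \cite{La}. Almost K\"ahler versions were proved for several rational and ruled surfaces in \cite{LZ,Zh}. A Nakai--Moishezon criterion is also stated in the preprint \cite{WWZ}, which builds on the potential theory developed in \cite{TWZZ2} for the case $\dim H_J^-=b^+-1$. We claim no priority for that criterion, although our proof is independent.

Donaldson \cite{Do2} asked whether $\Kt\ne\emptyset$ implies $\Kc\neq\emptyset$. After the work in \cite{Ta2,TWZZ2}, this was recently proved in general in \cite{OAI}, where $\Kc$ is also characterised in terms of $\Kt$. To our knowledge, no earlier result describes either cone by curves for generic $J$ when $b^+>1$.

Theorem \ref{main} follows from two results which do not need condition \eqref{rational}. The first says that, apart from the curves, the two cones are dual to each other.

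\begin{introtheorem}\label{tech1}
If $J$ is tamed, then $\Kc\neq\emptyset$, and the following hold.
\begin{enumerate}
\item A class in $H^2(M,\R)$ lies in $\Kt$ if and only if it is positive on every curve and on $\overline{\Kc}\setminus\{0\}$.
\item A class in $H_J^+$ lies in $\Kc$ if and only if it is positive on every curve and on $(\overline{\Kt}\cap H_J^+)\setminus\{0\}$.
\end{enumerate}
\end{introtheorem}

The first assertion is the theorem of \cite{OAI}, and (2) is a version with curves of the characterisation given there.

\begin{introcorollary}\label{cor two}
Let $\Omega$ be a closed form taming $J$.
\begin{enumerate}
\item Let $\Gamma_1,\dots,\Gamma_m$ be curves, and let $\alpha=[\Omega]+\sum a_i\Gamma_i$ with $a_i\geq0$. If $\alpha\cdot\Gamma_i>0$ for all $i$, then $\alpha\in\Kt$. If in addition $\Omega$ is compatible, then $\alpha\in\Kc$.
\item If $\dim H_J^-=b^+-1$, then $\Kc$ consists of the $\alpha\in H_J^+$ with $\alpha^2>0$, $\alpha\cdot[\Omega]>0$, and $\alpha\cdot\Gamma>0$ for every curve $\Gamma$.
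\end{enumerate}
\end{introcorollary}

Part (1) extends the inflation lemmas of \cite{Mc,Bus,CPP} to arbitrary singular configurations, with $J$ fixed.

The second result produces the curves. Donaldson \cite{Do1} constructed symplectic surfaces dual to $k[\omega]$, which are holomorphic for a perturbation of $J$ depending on $k$. In dimension four, we can move the surface instead of $J$.

\begin{introtheorem}\label{tech2}
Let $\omega$ be a compatible form with integral class. For every sufficiently large $k$, there is a smoothly embedded connected curve $\Gamma_k$ in the class $k[\omega]$. Moreover, $k^{-1}\Gamma_k\to\omega$ as currents.
\end{introtheorem}

When $b^+=1$, possibly singular representatives are provided by \cite{Ta1,LL}. When $b^+>1$, the Gromov--Taubes invariant of $k[\omega]$ vanishes for large $k$, so it does not detect the curves $\Gamma_k$.

\subsection{Article outline and proof strategy}
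We take the notion of an Aeppli slice from Kwong's proof of the homogeneous Fino--Vezzoni conjecture \cite{Kw}. He symmetrises, and then studies the volume on an Aeppli slice, where it is log-concave, bounded, and maximal at the balanced metric. Cao and Chen \cite{CC} obtain the required boundedness from a taming form.

In Section \ref{sec2}, we prove Theorem \ref{tech1} by applying a volume bound to an Aeppli slice of \textit{currents}, using a smoothing operator. The bound controls both the failure of a positive current to be closed and the oscillation of its tangent lines (Proposition \ref{bounds}). This forces the part with positive density to be a sum of curves (Proposition \ref{siu}).

Section \ref{sec3} contains the proof of Theorem \ref{tech2}. Donaldson's surfaces fill $M$ so evenly that their deformation operator can be inverted by homogenisation. Section \ref{sec4} deduces Theorem \ref{main} and the corollaries, and Appendix \ref{secA} treats the smoothing operator.

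\subsection{Sources of the methods}
The duality between forms and currents is due to Sullivan \cite{Su} and Harvey--Lawson \cite{HL}. On complex surfaces, the volume identity \eqref{volume} underlies \cite{Bu,La} and the energy of \cite{FS}. Completing a separating current to a closed one, smoothing it, and splitting it by density is a scheme we associate with \cite{OAI}. We claim no priority for those estimates, and we assume no result from that paper. Proposition \ref{siu} is a form of Siu's decomposition \cite{Siu}; for closed positive currents on almost complex manifolds, compare \cite{El,TWZZ2}. The iteration in Lemma \ref{inverse} is the compactness method of Avellaneda and Lin \cite{AL}.

\section{Proof of Theorem \ref{tech1}}\label{sec2}
Fix a $J$-Hermitian metric $g$, and put $F=g(J\cdot,\cdot)$. Write $\varphi=\varphi^++\varphi^-$ for the invariant and anti-invariant parts of a $2$-form. The bundle $\Lambda^-$ of anti-invariant forms consists of self-dual forms. Its closed sections are therefore harmonic, and form a space $\Ha\cong H_J^-$.

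We view $2$-currents as forms with distribution coefficients, so that $Z(\varphi)=\int Z\wedge\varphi$. We identify a complex line $\ell\subset T_xM$ with its unit bivector $u\wedge Ju$. A current $P$ is \textit{positive} if $P(\varphi)\geq0$ whenever $\varphi(\ell)\geq0$ for all $\ell$. By the Riesz extension theorem, we can then write
$$P(\varphi)=\int\varphi(\ell)\,dV(x,\ell)$$
for a finite positive measure $V$ on the bundle of complex lines. Let $\mu$ be the projection of $V$ to $M$.

Let $\Z$ be the cone of closed currents $Z=P+Q$ with $P$ positive and $Q$ anti-invariant. Within a fixed class, the currents $P$ differ by Aeppli directions $(d\beta)^+$, so they form an Aeppli slice. If $Z$ is smooth, the volume of $P$ is given by
\begin{equation}\label{volume}
\int_M P\wedge P=Z\cdot Z-\|Q\|_{L^2}^2.
\end{equation}

\begin{lemma}\label{HB}
The following hold.
\begin{enumerate}
\item If $\alpha\cdot Z>0$ for all nonzero $Z\in\Z$ with $Q=0$, then $\alpha\in\Kt$.
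\item If $\alpha\in H_J^+$, and $\alpha\cdot Z>0$ for all $Z\in\Z$ with $P\ne0$ and $[Z]\in H_J^+$, then $\alpha\in\Kc$.
\item If $\Kc=\emptyset$, then there is $Z\in\Z$ with $P\neq0$ and $[Z]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\alpha\notin\Kt$. The Hahn--Banach theorem separates the representatives of $\alpha$ from the open cone of forms positive on all complex lines. This gives a nonzero closed positive current $Z$ with $\alpha\cdot Z\leq0$, and proves (1).

Lejmi's operator $q\mapsto(dd^*q)^-=\frac12(\Delta q)^-$ on $\Lambda^-$ is elliptic and self-adjoint, with kernel $\Ha$ \cite{Le}. Let $\mathsf G$ be its Green operator and $\mathsf h$ the projection onto $\Ha$. Then
$$\mathsf T\varphi:=\varphi-dd^*\mathsf G\varphi^--\mathsf h\varphi^-$$
is always invariant. The map $\mathsf T$ fixes invariant forms, kills $\Ha$, and preserves closedness. It also preserves exactness, since $\mathsf h\varphi^-=0$ for exact $\varphi$.

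For (2), suppose $\alpha\notin\Kc$, and separate within the space of invariant forms. We obtain a positive $P\neq0$ which kills exact invariant forms and is nonpositive on the invariant representatives of $\alpha$. Then $Z:=P\circ\mathsf T$ is closed, has invariant part $P$, and kills $\Ha$. Thus $[Z]\in H_J^+$ and $\alpha\cdot Z\leq0$. For (3), we can choose $P$ to kill all closed invariant forms, and then $Z$ kills all closed forms.
\end{proof}

Fix $r_0\in(0,1)$ with $4r_0$ below the injectivity radius. Write $\rho=\operatorname{dist}(x,y)$, and let $\Pi$ be Levi-Civita parallel transport from $x$ to a nearby point $y$. For $0<\e\leq r_0$ and positive currents $P,P'$, set
\begin{align*}
\D_\e(\mu,\mu')&:=\iint\big(\e^{-2}e^{-\rho/2\e}+\e^2\big)\,d\mu(x)\,d\mu'(y),\\
\T_\e(V,V')&:=\e^{-4}\iint_{\rho<\e}|\Pi\ell-\ell'|^2\,dV(x,\ell)\,dV'(y,\ell').
\end{align*}
Our smoothing operator is $S=S_\e:=(1+\e^2\Delta)^{-2}$. It commutes with $d$ and $*$, and preserves cohomology classes. Proposition \ref{smoothing} gives
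\begin{align}
\int_M SP\wedge SP'&\geq c\,\T_\e(V,V')-C\,\D_\e(\mu,\mu'),\label{S1}\\
|\la SP,SQ\ra|&\leq C\,\D_\e(\mu,\mu)^{1/2}\|SQ\|\label{S2}
\end{align}
for every anti-invariant $Q\in W^{-4,2}$. Here the norms and products are those of $L^2$.

If $Z\in\Z$, then the measure $P$ lies in $W^{-3,2}$. Since $Q$ is self-dual and $dQ=-dP$, ellipticity of $d+d^*$ gives $Q\in W^{-3,2}$. Expanding $\int SZ\wedge SZ'$, we obtain the following substitute for \eqref{volume}:
\begin{equation}\label{expand}
Z\cdot Z'=\int_M SP\wedge SP'+\la SP,SQ'\ra+\la SQ,SP'\ra+\la SQ,SQ'\ra.
\end{equation}

We also need a radial identity. Fix $x$, and put $X=\nabla(\rho^2/2)$ and $\lambda=\iota_XF$ on $B_{4r_0}(x)$. Then $d\lambda=2F+E$, where $|E|\leq C_0\rho$ and all derivatives of $E$ are bounded uniformly in $x$. Let $\top$ and $\perp$ denote the components along and normal to a given complex line. The form $X^\flat\wedge\lambda$ is invariant, and its value on that line is $|X^\top|^2$. Testing $dZ=0$ on $h(\rho^2)\lambda$, for smooth $h$ vanishing beyond $4r_0^2$, gives
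\begin{equation}\label{radial}
2\int\big(h(\rho^2)+h'(\rho^2)|X^\top|^2\big)\,dV=-Z\big(h(\rho^2)E\big).
\end{equation}
In the rest of this section, constants may depend on the currents.

\begin{proposition}\label{bounds}
If $Z\in\Z$, then $Q\in L^2$. Moreover, $\mu(B_r(x))\leq Cr^2$ and $\T_r(V,V)\leq C$ for all $x\in M$ and $r\leq r_0$.
\end{proposition}
\begin{proof}
Let $n(\e):=\sup_x\e^{-2}\mu(B_\e(x))$, which is finite for each $\e$. A ball of radius $m\e$ is covered by $Cm^4$ balls of radius $\e$, so $\D_\e(\mu,\mu)\leq C(1+n(\e))$. Therefore \eqref{S1}--\eqref{expand} give
\begin{equation}\label{half}
c\,\T_\e(V,V)+\tfrac12\|S_\e Q\|^2\leq C(1+n(\e)).
\end{equation}

Next, apply \eqref{radial} to $h(s)=(s+\e^2)^{-1}+C_0(s+\e^2)^{-1/2}$, cut off between $s=r_0^2$ and $s=4r_0^2$. For $\rho\leq r_0$, we have $h'<0$ and $|X^\top|\leq\rho$, so
$$2\big(h+h'|X^\top|^2\big)\geq\frac{2\e^2}{(\rho^2+\e^2)^2}+\frac{C_0}{(\rho^2+\e^2)^{1/2}},\qquad h|E|\leq\frac{C_0}{(\rho^2+\e^2)^{1/2}}+C_0^2.$$
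For $\rho\geq r_0$, all these terms are bounded. Hence $\e^{-2}\mu(B_\e(x))\leq C+2|Q(hE)|$.

Now $|\nabla^m(hE)|\leq C(\rho+\e)^{-1-m}$ for $m\leq4$. Thus $|(1+\e^2\Delta)^2(hE)|\leq C/\rho$, which is square integrable in dimension four. It follows that $|Q(hE)|\leq C\|S_\e Q\|$. By \eqref{half},
$$n(\e)\leq C+C(1+n(\e))^{1/2}.$$
So $n(\e)$ is bounded, and \eqref{half} gives the other two assertions.
\end{proof}

Put $m_r(y):=r^{-3}\mu(B_r(y))$. Then $\|m_r\|_{L^1}\leq Cr$ and $\|m_r\|_{L^\infty}\leq C/r$. Consequently,
\begin{equation}\label{weak}
m_r\text{ is bounded in }L^2,\text{ and tends weakly to zero as }r\to0.
\end{equation}
Call $Z\in\Z$ \textit{diffuse} if $r^{-2}\mu(B_r(x))\to0$ for $\mu$-almost every $x$.

\begin{proposition}\label{intersect}
If $Z,Z'\in\Z$ and $Z$ is diffuse, then $Z\cdot Z'\geq\la Q,Q'\ra$.
\end{proposition}
\begin{proof}
By Fubini's theorem and dominated convergence,
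$$\|m_r\|_{L^2}^2\leq C\int r^{-2}\mu(B_{2r}(x))\,d\mu(x)\longrightarrow0.$$
If $\rho<r$, then $B_r(x)\cap B_r(y)$ has volume at least $cr^4$. Hence
$$a(r):=r^{-2}(\mu\times\mu')\{\rho<r\}\leq C\la m_r,m_r'\ra\longrightarrow0.$$
The function $a$ is bounded on $(0,\infty)$, so
$$\D_\e(\mu,\mu')\leq C\e^2+\sum_{m\geq1}m^2e^{-(m-1)/2}a(m\e)\longrightarrow0.$$
By \eqref{S1}, the first term of \eqref{expand} has nonnegative lower limit.

By \eqref{S2} and Proposition \ref{bounds}, the functionals $q\mapsto\la S_\e P,S_\e q\ra$ are uniformly bounded on $L^2(\Lambda^-)$. For smooth $q$ they tend to $P(q)=0$, so they tend to zero for every $q$. The same holds for $P'$. Thus both mixed terms of \eqref{expand} tend to zero, while the last term tends to $\la Q,Q'\ra$.
\end{proof}

We quote two results from geometric measure theory.
\begin{itemize}
\item A closed $2$-current of finite mass is rectifiable, with real multiplicity, if its mass measure has positive upper $2$-density almost everywhere \cite[Theorem 32.1]{Si}.
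\item A closed integer rectifiable $2$-current in $M$ whose tangent planes are positively oriented complex lines is a finite sum of curves \cite{RT,DSS}; see \cite{DW} for this formulation.
\end{itemize}
We also use that distinct curves meet in finitely many points and have nonnegative intersection number \cite[Appendix E]{MS}.

\begin{proposition}\label{siu}
Every $Z\in\Z$ can be written as $Z=\sum_ic_i\Gamma_i+R$. Here the $\Gamma_i$ are at most countably many curves, $c_i>0$, the series converges in mass, and $R\in\Z$ is diffuse with anti-invariant part $Q$.
\end{proposition}
\begin{proof}
\textit{Step 1: the density exists.} Fix a smooth nonincreasing $\phi\geq0$ on $[0,\infty)$ which is positive on $[0,1/4]$, is supported in $[0,1)$, and satisfies $\int_{\R^2}\phi(|z|^2)=1$. Set
$$\Theta_r(x):=r^{-2}\int\phi(\rho^2/r^2)\,d\mu,\qquad W_r(x):=r^{-4}\int|\phi'(\rho^2/r^2)|\,|X^\perp|^2\,dV.$$
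Take $h(s)=\phi(s/r^2)$ in \eqref{radial}. Its right-hand side is $O(r^3)$ by Proposition \ref{bounds}, so
$$r\,\partial_r\Theta_r=2W_r+O(r).$$
Hence $\Theta_r$ converges pointwise and boundedly to a function $\Theta$, and $\int_0^{r_0}W_r\,dr/r\leq C$ uniformly in $x$. In particular, $\int W_r\,d\mu\to0$ along some sequence $r\to0$. We work along this sequence.

\textit{Step 2: the density is constant along $P$.} We claim that
\begin{equation}\label{tangential}
\int\big|d\Theta_r|_\ell\big|\,dV(x,\ell)\longrightarrow0.
\end{equation}
Fix $(x,\ell)$ and a unit vector $w\in\ell$. Extend $w$ by radial parallel transport, so that $\nabla w=O(\rho)$. Put $\psi=\phi(\rho^2/r^2)$, regarded as a function of $y$, and
$$\tau_r(x,\ell):=r^{-4}\int_{\rho<r}|\Pi\ell-\ell'|^2\,dV(y,\ell').$$
The first variation of distance gives
$$d\Theta_r(w)=-r^{-2}\int\big(d\psi(w^\perp)+d\psi(w^\top)\big)\,dV(y,\ell'),$$
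where the components are taken relative to $\ell'$. We have $|w^\perp|=|w\wedge(\ell'-\Pi\ell)|\leq|\ell'-\Pi\ell|$ and $d\psi(w^\perp)=2r^{-2}\phi'\la X^\perp,w^\perp\ra$. So the first summand contributes at most $C(W_r\tau_r)^{1/2}$.

For the second summand, test $dZ=0$ on $\psi\,\iota_wF$. If $\ell'=u\wedge Ju$, then $(d\psi\wedge\iota_wF)(\ell')=d\psi(w^\top)$, and
$$(d\iota_wF)(\ell')=\la(\nabla_uJ)w,Ju\ra-\la(\nab_{Ju}J)w,u\ra+O(\rho).$$
Each $\nabla_vJ$ is skew and anticommutes with $J$, so it maps $\ell'$ into its orthogonal complement. The last display is therefore $O(\rho+|w^\perp|)$. Altogether,
$$\big|d\Theta_r|_\ell\big|\leq C(W_r\tau_r)^{1/2}+Cr(1+\tau_r^{1/2})+Cr^{-3}\int_{B_r(x)}|Q|.$$
Integrate with respect to $V$. The first two terms tend to zero, because $\int\tau_r\,dV=\T_r(V,V)$ is bounded. The third becomes $C\int|Q|\,m_r$, which tends to zero by \eqref{weak}. This proves \eqref{tangential}.

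\textit{Step 3: the superlevel sets are curves.} Let $f$ be smooth with $f(0)=0$, and let $\beta$ be a $1$-form. Then $Z(d(f(\Theta_r)\beta))=0$. The contribution of $Q$ tends to zero by \eqref{weak}, since $\Theta_r+|d\Theta_r|\leq Cm_r$. By \eqref{tangential}, we get $P(f(\Theta)\,d\beta)=0$. Taking bounded pointwise limits in $f$, we find that
$$P_t:=\mathbf 1_{\{\Theta>t\}}\Theta^{-1}P$$
is closed for every $t>0$.

Its mass measure is comparable to $\mu_t:=\mathbf 1_{\{\Theta>t\}}\Theta^{-1}\mu$. By Lebesgue differentiation with respect to $\mu$,
$$r^{-2}\int\phi(\rho^2/r^2)\,d\mu_t\longrightarrow1\qquad\text{for $\mu_t$-almost every }x.$$
Hence $P_t$ is rectifiable. As $P_t$ is positive, its tangent planes are positively oriented complex lines, so its mass measure equals $\mu_t$. The last limit now shows that its multiplicity is one. Thus $P_t$ is a finite sum of distinct curves.

The set of these curves grows as $t$ decreases. Therefore
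$$\mathbf 1_{\{\Theta>0\}}P=\int_0^\infty P_t\,dt=\sum_ic_i\Gamma_i,$$
and $R:=\mathbf 1_{\{\Theta=0\}}P+Q$ is closed and diffuse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech1}]
Let $\Omega$ tame $J$. Suppose $\Kc=\emptyset$, take $Z$ from Lemma \ref{HB}(3), and let $R$ be its diffuse part. Then $0=R\cdot Z\geq\|Q\|^2$, so $Q=0$. This gives the contradiction $0=Z(\Omega)=P(\Omega)>0$. We may therefore fix a compatible form $\omega$.

The wedge product of a taming form and a compatible form is positive. Also, $\Kt$ is open in $H^2(M,\R)$, $\Kc$ is open in $H_J^+$, and the intersection form is nondegenerate on both spaces. Hence the conditions in (1) and (2) are necessary.

For sufficiency, let $Z=\sum c_i\Gamma_i+R$ be one of the currents to be tested in Lemma \ref{HB}(1) or (2), respectively. In both cases $[R]\in H_J^+$.

In case (1), $Q=0$, so $R\cdot Z'\geq0$ for all $Z'\in\Z$ by Proposition \ref{intersect}. Lemma \ref{HB}(2) gives $[R]+t[\omega]\in\Kc$ for $t>0$. Thus $[R]\in\overline{\Kc}$.

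In case (2), $R\cdot Z'\geq0$ whenever $Q'=0$. Lemma \ref{HB}(1) gives $[R]+t[\omega]\in\Kt$ for $t>0$. Thus $[R]\in\overline{\Kt}\cap H_J^+$.

In either case, the hypothesis gives $\alpha\cdot R\geq0$, with equality only if $[R]=0$. If $[R]=0$, then $R(\omega)=0$, so the invariant part of $R$ vanishes and at least one curve occurs in $Z$. Hence $\alpha\cdot Z>0$, and Lemma \ref{HB} applies.
\end{proof}

\section{Proof of Theorem \ref{tech2}}\label{sec3}
Let $g=\omega(\cdot,J\cdot)$ and $\e=k^{-1/2}$. Unless stated otherwise, all norms, balls and integrals in this section refer to the metric $kg$. Constants are independent of $k$, and $k$ is large.

Fix a connection $\nabla$ on $TM$ preserving $g$ and $J$. Its torsion and the Nijenhuis tensor are $O(\e)$. Their derivatives and the curvature are $O(\e^2)$. On balls of radius at most $c/\e$, we trivialise $\Lambda^-$ by radial parallel transport. The connection form is then $O(\e)$, with all derivatives.

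Let $L$ be a Hermitian line bundle with curvature $-2\pi i\omega$. By Donaldson's theorem \cite{Do1} (see \cite{Au} for the higher derivatives), there are $\eta>0$ and sections $s$ of $L^k$ such that
\begin{equation}\label{don}
|\nabla^ms|\leq C_m,\qquad|\nabla^m\bar\partial s|\leq C_m\e\quad(m\geq0),\qquad|s|+|\partial s|\geq\eta.
\end{equation}
The surface $\Sigma=s^{-1}(0)$ is dual to $k[\omega]$. By \eqref{don} and the implicit function theorem:
\begin{itemize}
\item $\Sigma$ has uniformly bounded geometry, and a tubular neighbourhood of uniform radius;
\item $T\Sigma$ is within $O(\e)$ of a field of complex lines, with all derivatives;
\item $|s|\geq c\min\{1,\operatorname{dist}(\cdot,\Sigma)\}$.
\end{itemize}
In particular, $\Sigma\cap B_r$ has area at most $Cr^4$ for $r\geq1$, and $|s|^{-1}$ and $|\log|s||$ have bounded integrals on unit balls.

Write $\nabla s/s=d\log|s|+2\pi i\gamma$. Then $|\gamma|\leq C/|s|$, and the Poincar\'e--Lelong formula reads
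\begin{equation}\label{PL}
\int_\Sigma\varphi=\int_Mk\omega\wedge\varphi+\int_M\gamma\wedge d\varphi.
\end{equation}

\begin{lemma}\label{connected}
There is $R_1$ such that every ball of radius $R_1$ meets $\Sigma$. For every $R$ there is $R'$ such that, for large $k$, any two points of $\Sigma$ at distance at most $R$ in $M$ are joined in $\Sigma$ by a path of length at most $R'$.
\end{lemma}
\begin{proof}
Apply \eqref{PL} to $\varphi=\chi k\omega$, where $\chi$ is a standard cutoff on a ball of radius $R$. The right-hand side is at least $cR^4-CR^3$, which proves the first assertion.

Suppose the second fails along a sequence $k\to\infty$. Using normal coordinates and a radial gauge at one of the two points, pass to a smooth limit on compact sets. We get an entire function $s$ on $\mathbb C^2$ which satisfies \eqref{don} for the norm $|s|e^{-\pi|z|^2/2}$. A path in its zero set is a limit of paths of bounded length in the surfaces $\Sigma$. So the zero set is disconnected, say $\Sigma'\sqcup\Sigma''$.

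By \eqref{don}, the two pieces are a positive distance apart. Choose a function $\chi$ with bounded derivatives which equals $1$ and $0$ on uniform neighbourhoods of $\Sigma'$ and $\Sigma''$, respectively. Then $b:=\bar\partial\chi/s$ is $\bar\partial$-closed, $|b|\leq Ce^{-\pi|z|^2/2}$, and the derivatives of $b$ decay rapidly. The Cauchy transform in the first variable gives a solution of $\bar\partial u=b$ which tends to zero at infinity.

Given $z$, choose a unit vector $w$ Hermitian orthogonal to $z$. The Cauchy--Pompeiu formula on the line $z+\mathbb Cw$ gives
$$|u(z)|\leq C\int_{\mathbb C}|t|^{-1}e^{-\pi(|z|^2+|t|^2)/2}\leq Ce^{-\pi|z|^2/2}.$$
Thus $\chi-su$ is a bounded entire function taking both values $0$ and $1$, which is impossible.
\end{proof}

For a section $q$ of $\Lambda^-|_\Sigma$, put $|q|_\e:=|\nabla q|+\e|q|$. We extend $q$ approximately to $M$ as follows. Choose a maximal $1$-separated set $\{x_i\}\subset\Sigma$, and a partition of unity $\chi_i$ on $M$, with bounded derivatives, subordinate to the balls $B_{R_1+2}(x_i)$. In the radial trivialisation at $x_i$, let $q_i$ be the mean of $q$ over a disc in $\Sigma$ of small fixed radius about $x_i$. Set $\hat q:=\sum\chi_iq_i$. There is a fixed $R$ such that, for $p=1,2$ and $x\in M$,
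\begin{equation}\label{extension}
\begin{gathered}
\sup_{B_1(x)}|\hat q|^p\leq C\int_{\Sigma\cap B_R(x)}|q|^p,\\
\sup_{B_1(x)}|\nabla\hat q|^p+\int_{\Sigma\cap B_1(x)}|q-\hat q|^p\leq C\int_{\Sigma\cap B_R(x)}|q|_\e^p.
\end{gathered}
\end{equation}
The first bound is immediate. For the second, Lemma \ref{connected} joins any two discs near $x$ by a chain of boundedly many overlapping discs. Apply the Poincar\'e inequality along these chains, in one trivialisation over $B_R(x)$, and use $\sum d\chi_i=0$. The connection forms account for the term $\e|q|$.

We next describe $\Sigma$ at large scales. Suppose $k_j,r_j\to\infty$, with either $\e_jr_j=1$ or $\e_jr_j\to0$, and divide the metric $k_jg$ by $r_j^2$. In the first case we recover $(M,g,\omega)$, and we put $U=M$. In the second case, unit balls converge in normal coordinates to the unit ball of $\mathbb C^2$. We then write $\omega$ for its standard form and put $U=B_{1/2}$. Let $\nu_j$ be $r_j^{-4}$ times the $k_jg$-area measure of $\Sigma$.

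\begin{lemma}\label{limit}
Work in the rescaled metrics. Let $u_j$ and $\hat u_j$ be sections of $\Lambda^-$ over $\Sigma\cap U$ and $U$, respectively. Suppose $\|u_j-\hat u_j\|_{L^2(\nu_j)}\to0$, and that $\hat u_j$ and $x\mapsto\sup_{B_{1/r_j}(x)}|\nabla\hat u_j|$ are bounded in $L^2(U)$. Then a subsequence of $\hat u_j$ converges weakly in $W^{1,2}$ to some $u$, and:
\begin{enumerate}
\item if $w$ is smooth and $K$ is a compact subset of an open set $U'\subseteq U$, then
$$\limsup\int_K|u_j-w|^2\,d\nu_j\leq C\int_{U'}|u-w|^2;$$
\item if $A:\Lambda^-\to\Lambda^2$ is a smooth compactly supported bundle map, then
$$\int(Au_j)(T\Sigma)\,d\nu_j\longrightarrow\int Au\wedge\omega.$$
\end{enumerate}
\end{lemma}
\begin{proof}
By Rellich's theorem, we may assume that $\hat u_j\to u$ strongly in $L^2$. The value of $|\hat u_j-w|^2$ at a point $y$ is bounded by a constant times the average, over $x\in B_{1/r_j}(y)$, of
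$$|\hat u_j-w|^2(x)+r_j^{-2}\sup_{B_{1/r_j}(x)}|\nabla(\hat u_j-w)|^2.$$
Integrating in $y$ and using $\nu_j(B_{1/r_j}(x))\leq Cr_j^{-4}$ gives (1). If $u_j$ and $u$ are replaced by a fixed smooth $w$, then (2) follows from \eqref{PL}, whose last term contributes $O(1/r_j)$. The general case follows from (1), by approximating $u$ in $L^2$.
\end{proof}

The space $\Ha$ is finite-dimensional. Together with \eqref{PL}, this gives, for $h\in\Ha$,
\begin{equation}\label{harm}
\sup_M|\nabla h|\leq C\e\sup_M|h|,\qquad\int_\Sigma|h|^2\geq c\e^{-4}\sup_M|h|^2.
\end{equation}

We now set up the equation. Let $\tilde q$ be the extension of $q$ to the tubular neighbourhood which is $\nabla$-parallel along normal geodesics. For a small normal field $v$, put $f_v=\exp v:\Sigma\to M$. Define a section $\F(v)$ of $\Lambda^-|_\Sigma$ by
$$\la\F(v),q\ra\,dA=f_v^*\tilde q\qquad\text{for all }q.$$
Then $\F(v)=0$ exactly when $f_v(\Sigma)$ has complex tangent planes. Write $\F(v)=\F(0)+Dv+\N(v)$, where $D$ is the linearisation. We measure $v$ in $C^{1,1/2}$, and sections $a$ of $\Lambda^-|_\Sigma$ in the norm
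$$\|a\|_*:=\|a\|_{C^{0,1/2}}+\sup\Big\{\int_\Sigma\la a,q\ra:\int_\Sigma|q|_\e\leq1\Big\}.$$

\begin{lemma}\label{nonlinear}
We have $\|\F(0)\|_*\leq C\e$. On a ball of fixed radius in $C^{1,1/2}$,
$$\|\N(v)-\N(v')\|_*\leq C(\|v\|+\|v'\|)\|v-v'\|.$$
\end{lemma}
\begin{proof}
The section $\F(v)$ is a smooth function of $(v,\nabla v)$ with uniform bounds, and $\F(0)=O(\e)$ with all derivatives. This settles the H\"older parts of both estimates.

At a point $\exp_xw$, the form $d\tilde q$ is a linear function of $\nabla q(x)$ and $\e q(x)$, with uniformly smooth coefficients. Indeed, the terms without $\nabla q$ come from torsion and curvature. Stokes' theorem for the homotopy $f_{tv}$ therefore gives
\begin{equation}\label{stokes}
\int_\Sigma\la\F(v)-\F(0),q\ra=\int_\Sigma\la a_1(v,\nabla v),\nabla q\ra+\e\la a_0(v,\nabla v),q\ra,
\end{equation}
where $a_0$ and $a_1$ are smooth with uniform bounds. Taylor's theorem proves the estimate for $\N$.

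Since $\omega\wedge\hat q=0$, formula \eqref{PL} gives
$$\int_\Sigma\la\F(0),q\ra=\int_\Sigma\la\F(0),q-\hat q\ra+\int_M\gamma\wedge d\hat q.$$
By \eqref{extension}, the first term is at most $C\e\int|q|_\e$. Put $d^cf=-df\circ J$. By \eqref{don}, $2\pi\gamma=d^c\log|s|+O(\e/|s|)$, and the error again contributes at most $C\e\int|q|_\e$.

For smooth $f$, the form $(dd^cf)^-$ is a contraction of $df$ with the Nijenhuis tensor. Two integrations by parts give
$$\Big|\int_Md^cf\wedge d\hat q\Big|\leq C\int_M|f|\big(\e|\nabla\hat q|+\e^2|\hat q|\big).$$
By density, this holds for $f=\log|s|\in W^{1,1}$. One more use of \eqref{extension} finishes the proof.
\end{proof}

Let $e_1,e_2$ be an oriented orthonormal frame of $\Sigma$. Linearising the Stokes formula \eqref{stokes}, we find $\la D^*q,v\ra=d\tilde q(v,e_1,e_2)$. Let $I$ be the parallel complex structure $Iq=q(J\cdot,\cdot)$ on $\Lambda^-$. Since $e_2=Je_1+O(\e)$,
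$$\la D^*q,v\ra=(I\nabla_{e_1}q-\nabla_{e_2}q)(e_1,v)+O(\e)(|\nabla q|+|q|)|v|.$$
In particular, $DD^*$ is uniformly elliptic.

The map $q\mapsto\sqrt2\,q(e_1,\cdot)$ is, up to $O(\e)$, an isometry onto the conormal bundle. When two of the leading terms are multiplied, the mixed products form $\pm\la I\nabla q\wedge\nabla p\ra$. This differs from an exact form by a curvature term of size $O(\e^2)|q||p|$. Hence, for sections $p$ and $q$,
\begin{equation}\label{garding}
\Big|\int_\Sigma2\la D^*q,D^*p\ra-\la\nabla q,\nabla p\ra\Big|\leq C\e\int_\Sigma|q|_\e|p|_\e+|q|\,|p|_\e+|q|_\e|p|.
\end{equation}

\begin{lemma}\label{coercive}
If $q$ is $L^2$-orthogonal to $\Ha|_\Sigma$, then $\int_\Sigma|q|_\e^2\leq C\int_\Sigma|D^*q|^2$.
\end{lemma}
\begin{proof}
By \eqref{garding}, $\int|q|_\e^2\leq C\int|D^*q|^2+C\e^2\int|q|^2$. Suppose the lemma fails along $k_j\to\infty$, and return to the metric $g$. We obtain sections $q_j$, orthogonal to $\Ha|_\Sigma$, whose $L^2(\nu_j)$ norms satisfy
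$$\|q_j\|=1,\qquad\|\nabla q_j\|\leq C,\qquad\|D^*q_j\|\to0.$$
By \eqref{extension}, Lemma \ref{limit} applies. The limit $q$ is nonzero by part (1) with $w=0$. It is orthogonal to $\Ha$ by part (2) with $Aq=\la q,h\ra\omega$.

Let $Y$ be a vector field on $M$. On $2$-forms, $\mathcal L_Y=\nabla_Y+A_Y$ for a smooth bundle map $A_Y$. Cartan's formula gives
$$\int\la D^*q_j,Y^\perp\ra\,d\nu_j=\int(\nabla_Y\tilde q_j+A_Yq_j)(T\Sigma)\,d\nu_j.$$
The form $\nabla_Y\tilde q_j$ is anti-invariant, so its value on $T\Sigma$ is $O(\e_j)|\nabla q_j|$. Passing to the limit, we get
$$0=\int_MA_Yq\wedge\omega=\int_M\mathcal L_Yq\wedge\omega=-\int_Mq\wedge d\iota_Y\omega.$$
Since $\iota_Y\omega$ is an arbitrary $1$-form, $q$ is closed. Thus $q\in\Ha$, a contradiction.
\end{proof}

\begin{lemma}\label{inverse}
There is a linear map $G$ such that, for every $a\in C^{0,1/2}(\Lambda^-|_\Sigma)$,
$$DGa-a\in\Ha|_\Sigma,\qquad\|Ga\|_{C^{1,1/2}}\leq C\e^{-1/4}\|a\|_*.$$
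\end{lemma}
\begin{proof}
\textit{Step 1: the global estimate.} Assume $\|a\|_*\leq1$. By Lemma \ref{coercive} and the Lax--Milgram theorem, there are unique $q\perp\Ha|_\Sigma$ and $h\in\Ha$ with $DD^*q=a+h$. Set $Ga:=D^*q$.

The area of $\Sigma$ is $O(\e^{-4})$, so testing with $q$ gives
\begin{equation}\label{energy}
\int_\Sigma|q|_\e^2\leq C\e^{-4}.
\end{equation}
Testing with $h$ gives $\int|h|^2\leq C\int(1+|q|_\e)|h|_\e$. By \eqref{harm}, it follows that $\sup|h|\leq C\e$ and $\|h\|_*\leq C$. Hence
\begin{equation}\label{weakeq}
\Big|\int_\Sigma\la D^*q,D^*p\ra\Big|\leq C\int_\Sigma|p|_\e\qquad\text{for all }p.
\end{equation}

\textit{Step 2: descent to unit scale.} For $x\in\Sigma$ and a positive integer $j$, define
$$\Phi(r)^2:=j^2+r^{-4}\int_{\Sigma\cap B_r(x)}\big(|\nabla q|^2+j^2\e^2|q|^2\big).$$
We claim that there is $\theta\in(0,1/32)$ such that, for all large $j$, and uniformly in $k$, $a$ and $x$,
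\begin{equation}\label{decay}
\Phi(\theta r)\leq\theta^{-1/4}\Phi(r)\qquad\text{whenever }j\leq r\leq(j^2\e)^{-1}.
\end{equation}

Fix $\theta$, and suppose there are counterexamples with $j\to\infty$, at radii $r=r_j$. Then $r\to\infty$ and $j\e r\to0$. Trivialise $\Lambda^-$ over $B_r(x)$, and let $c_j$ be the mean of $\hat q$ on $B_{r/2}(x)$. By \eqref{extension}, $j\e|c_j|\leq C\Phi(r)$. Rescale the ball to unit size, and put
$$u_j:=\frac{q-c_j}{r\Phi(r)},\qquad\hat u_j:=\frac{\hat q-c_j}{r\Phi(r)}.$$
By \eqref{extension} and the Poincar\'e inequality on $B_{1/2}$, Lemma \ref{limit} applies. The limit satisfies $\|u\|_{W^{1,2}}\leq C$.

Take $p=r\psi$ in \eqref{garding} and \eqref{weakeq}, with $\psi$ supported in $B_{1/4}$, and divide by $r^4\Phi(r)$. This gives
\begin{equation}\label{almost}
\Big|\int\la du_j,d\psi\ra\,d\nu_j\Big|\leq C(j^{-1}+\e r)\|\psi\|_{W^{1,2}(\nu_j)},
\end{equation}
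where derivatives are taken along $\Sigma$.

For fixed smooth $\psi$, the Hodge star of $\Sigma$ sends $d\psi$ to $d^c\psi+o(1)$, where $d^c$ is now that of $\mathbb C^2$. By Stokes' theorem and Lemma \ref{limit}(2), applied to each component, the integral in \eqref{almost} tends to $-\int u\,dd^c\psi\wedge\omega$. So $u$ is harmonic on $B_{1/4}$, and $|du|\leq C$ on $B_{1/8}$.

Now take $\psi=\zeta^2(u_j-u(0))$, where $\zeta$ is a standard cutoff equal to $1$ on $B_\theta$ and supported in $B_{2\theta}$. With Lemma \ref{limit}(1), we obtain
$$\limsup\int_{B_\theta}|du_j|^2\,d\nu_j\leq C\theta^{-2}\int_{B_{4\theta}}|u-u(0)|^2\leq C\theta^4.$$
Also, $j\e|q|/\Phi(r)\leq C+j\e r|u_j|$ and $j\leq\Phi(r)$. Hence $\limsup\Phi(\theta r)/\Phi(r)\leq C_1$, with $C_1$ independent of $\theta$. This is a contradiction if $\theta^{-1/4}>C_1$, and \eqref{decay} follows.

Fix a large $j\geq1/\theta$. By \eqref{energy}, $\Phi((j^2\e)^{-1})\leq C$. Iterating \eqref{decay} until the radius lies in $[\theta j,j)$ gives
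$$\int_{\Sigma\cap B_1(x)}|q|_\e^2\leq C\e^{-1/2}.$$

\textit{Step 3: the local estimate.} Let $q_0$ be the mean of $q$, in the radial trivialisation, over a small disc about $x$. On this disc,
$$\|q-q_0\|_{L^2}+\e|q_0|\leq C\e^{-1/4},\qquad\|D^*q_0\|_{C^{1,1/2}}\leq C\e|q_0|.$$
The interior Schauder estimate for $DD^*(q-q_0)=a+h-DD^*q_0$ gives the required bound on $D^*q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech2}]
By Lemmas \ref{nonlinear} and \ref{inverse}, the map $v\mapsto-G(\F(0)+\N(v))$ preserves a ball of radius $C\e^{3/4}$ in $C^{1,1/2}$. Its Lipschitz constant there is $O(\e^{1/2})$. Its fixed point satisfies $\F(v)=h|_\Sigma$ for some $h\in\Ha$.

Since $h$ is closed and $\omega\wedge h=0$, we have $\int_\Sigma f_v^*h=0$. On the other hand, by \eqref{harm}, the parallel transport of $h(f_v(x))$ back to $x$ differs from $h(x)$ by at most $C\e\sup|h|$. Therefore
$$0=\int_\Sigma f_v^*h\geq(c-C\e)\,\e^{-4}\sup|h|^2,$$
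and $h=0$.

Thus $\Gamma_k:=f_v(\Sigma)$ is an embedded $C^{1,1/2}$ surface whose tangent planes are positively oriented complex lines. It is smooth by elliptic regularity, and connected by Lemma \ref{connected}. Finally, $k^{-1}\Sigma\to\omega$ by \eqref{PL}, and $k^{-1}(\Gamma_k-\Sigma)\to0$ by Stokes' theorem and the bound on $v$.
\end{proof}

\section{Proof of Theorem \ref{main} and the corollaries}\label{sec4}

\begin{proof}[Proof of Theorem \ref{main}]
By assumption, $H_J^+=(H_J^-)^\perp$ is rational, so rational classes are dense in $\Kc$. Theorem \ref{tech2} then gives $\overline{\Kc}\subseteq\overline\Cu$. By Theorem \ref{tech1}(1), every class positive on $\overline\Cu\setminus\{0\}$ lies in $\Kt$. The converse holds because $\Kt$ is open and its elements are nonnegative on $\overline\Cu$.

It follows that $\overline{\Kt}\cap H_J^+$ is the dual cone of $\overline\Cu$ in $H_J^+$. By the bipolar theorem, a class in $H_J^+$ is positive on the nonzero elements of this dual cone exactly when it lies in $\operatorname{int}\overline\Cu=\operatorname{int}\Cu$. Theorem \ref{tech1}(2) now gives the formula for $\Kc$.
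\end{proof}

\begin{proof}[Proof of Corollary \ref{cor two}]
In (1), the class $\alpha$ is positive on every curve, since distinct curves intersect nonnegatively. Moreover, $\alpha\cdot\beta\geq[\Omega]\cdot\beta$ for all $\beta\in\overline{\Kt}$. Both assertions follow by applying Theorem \ref{tech1} first to $[\Omega]$ and then to $\alpha$.

In (2), the space $H_J^+$ has signature $(1,b^-)$. Taming classes have positive square, and remain taming after projection to $H_J^+$. So the convex set $\Kt\cap H_J^+$ lies in one component $\mathcal P$ of $\{\alpha\in H_J^+:\alpha^2>0\}$, namely the one where $\alpha\cdot[\Omega]>0$. Also, $\overline{\Kt}\cap H_J^+\subseteq\overline{\mathcal P}$. Every element of $\mathcal P$ is positive on $\overline{\mathcal P}\setminus\{0\}$, so Theorem \ref{tech1}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor one}]
The space $H_J^-$ is positive definite and orthogonal to a compatible class, so it vanishes when $b^+=1$. Thus Theorem \ref{main} applies, and Corollary \ref{cor two}(2) gives $\Kt=\Kc$. By Theorem \ref{tech2}, some curve has its class in $\Kc$. A class of positive square which is positive on this curve lies in $\mathcal P$, which gives the last equivalence.
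\end{proof}

\appendix
\section{The smoothing operator}\label{secA}
We use the notation of Section \ref{sec2}.

\begin{proposition}\label{smoothing}
The inequalities \eqref{S1} and \eqref{S2} hold for $0<\e\leq r_0$, with constants depending only on $(M,J,g)$.
\end{proposition}
\begin{proof}
Let $H_t$ be the heat kernel on $2$-forms, and put $\kappa_t=\chi(\rho)(4\pi t)^{-2}e^{-\rho^2/4t}$. Here $\chi\geq0$ equals $1$ on $[0,r_0]$ and vanishes beyond $2r_0$. The leading coefficient in the uniform short-time expansion of $H_t$ is $(1+O(\rho^2))\Pi$ \cite[Section 2.5]{BGV}. Since $H_t$ is bounded for $t\geq1$, we have, for all $t>0$,
\begin{equation}\label{heat}
|H_t-\kappa_t\Pi|+t|H_t|+\rho^2\kappa_t\leq Cw_t,\qquad w_t:=t^{-1}e^{-\rho^2/8t}+t.
\end{equation}
By the spectral theorem,
\begin{equation}\label{subordinate}
S_\e^2=\frac16\int_0^\infty\sigma^3e^{-\sigma}e^{-\sigma\e^2\Delta}\,d\sigma.
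\end{equation}
The inequality $\sigma/2+\rho^2/(8\sigma\e^2)\geq\rho/2\e$ gives
\begin{equation}\label{weights}
\int_0^\infty(\sigma^2+\sigma^3)e^{-\sigma}w_{\sigma\e^2}\,d\sigma\leq C\big(\e^{-2}e^{-\rho/2\e}+\e^2\big).
\end{equation}

The self-dual and anti-self-dual parts of a unit simple bivector both have squared length $1/2$. So two such bivectors $\xi,\xi'$, with self-dual parts $a,a'$, satisfy
$$*(\xi\wedge\xi')=\tfrac12|\xi-\xi'|^2-|a-a'|^2.$$
The self-dual part of every complex line is $F/2$, and $|\Pi F_x-F_y|\leq C\rho$. Hence
$$*(\Pi\ell\wedge\ell')\geq\tfrac12|\Pi\ell-\ell'|^2-C\rho^2.$$
Combining this with \eqref{heat}, we obtain
$$\int_Me^{-t\Delta}P\wedge P'\geq\iint\Big(\tfrac12\kappa_t|\Pi\ell-\ell'|^2-Cw_t\Big)\,dV\,dV'.$$
We have $\kappa_{\sigma\e^2}\geq c\e^{-4}$ for $1\leq\sigma\leq2$ and $\rho<\e$. So \eqref{subordinate} and \eqref{weights} give \eqref{S1}. In the same way, the bound on $t|H_t|$ gives
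\begin{equation}\label{size}
\e^2\|S_\e P\|^2\leq C\,\D_\e(\mu,\mu).
\end{equation}

Let $\varpi$ be the orthogonal projection onto $\Lambda^-$, and set
$$B:=S\varpi S^{-1}-\varpi=S\big(2\e^2[\varpi,\Delta]+\e^4[\varpi,\Delta^2]\big).$$
The commutators have orders at most $1$ and $3$, because $\Delta$ has scalar symbol. For $0\leq m\leq4$, the map $S:W^{-m,2}\to L^2$ has norm at most $C\e^{-m}$. Thus $\|B\|_{L^2\to L^2}\leq C\e$.

Since $\varpi P=0$ and $\varpi Q=Q$, we have $\varpi SP=-BSP$ and $(1-\varpi)SQ=BSQ$. Therefore
$$|\la SP,SQ\ra|\leq|\la\varpi SP,SQ\ra|+|\la SP,(1-\varpi)SQ\ra|\leq C\e\|SP\|\,\|SQ\|.$$
Together with \eqref{size}, this proves \eqref{S2}.
\end{proof}

\end{document}
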